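\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\begin{document}
\baselineskip=18pt

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\psp}{\vspace{0.4cm}}
\newcommand{\ptl}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\lmd}{\lambda}
\newcommand{\G}{\Gamma}
\newcommand{\mbb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cD}{{\cal D}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\up}{\uparrow}

\begin{center}{\Large \bf Differential Operators between Line Bundles}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}{\Large \bf on Flag Varieties and Singular Vectors}\end{center}
\begin{center}{\Large \bf in Generalized Verma Modules}\end{center}

\begin{abstract}{Given a parabolic subgroup $P$ of a complex semisimple group $G$, we determine all global differential operators between any two line bundles on $G/P$, twisted ones included. Their symbols are exactly the sections of one line bundle on $T^*(G/P)$. This line bundle is found by finitely many reflections in a root system attached to the relative invariants of $P$. We deduce a closed formula for the number of scalar singular vectors in the tensor product of a scalar generalized Verma module with any finite-dimensional module. No regularity, integrality or dominance is assumed. As an application, we determine the $G$-module of global symmetries of every invariant operator between line bundles.}\end{abstract}

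\section{Introduction}

The Borel-Weil theorem describes the maps of order zero between two line bundles on a flag variety $G/P$. When $P$ is a Borel subgroup, the theorems of Verma [V] and Bernstein, Gel'fand and Gel'fand [BGG] describe the $G$-invariant differential operators between them, since such an operator is the same thing as a {\it singular vector} in a Verma module. Both results concern pieces of one object, the $G$-module of all global differential operators from one line bundle to another. Its multiplicities count singular vectors in tensor products $M_\lmd\otimes V$, where $M_\lmd$ is a scalar generalized Verma module and $V$ is finite-dimensional. In this paper, we determine this module for every $P$ and every pair of line bundles.

Borho and Brylinski [BBr] treated two equal line bundles: in that case every symbol comes from an operator. By Broer's vanishing theorem [Br], the same holds when the quotient of the two bundles is nef. For a Borel subgroup, the multiplicities are accessible through the work of Bernstein and Gel'fand [BG] and Joseph [Jo], and we claim no novelty for them. For general $P$, research has concentrated on the invariant operators, that is, on $V=\mbb{C}$. Lepowsky [L] began their study. Boe [Bo] classified them for Hermitian symmetric spaces. Matumoto classified them for maximal parabolic subgroups [M1] and for $gl(n,\mbb{C})$ [M3], and proposed a general picture in [M2]. Eastwood [E] and Gover and \v{S}ilhan [GS] determined the symmetries of the Laplacian and of its powers, which involve non-invariant operators.

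Explicit singular vectors in Verma modules were written by Malikov, Feigin and Fuchs [MFF] as products of complex powers of simple root vectors. Xu [X] realized these powers as operators on truncated power series and obtained a representation of $S_n$ that produces all singular vectors for $sl(n,\mbb{C})$. Xiao [Xi] extended this to all semisimple Lie algebras. For a general parabolic subgroup there are no suitable simple root vectors, and the Weyl group of $G$ does not act on the set of line bundles.

We replace the simple root vectors by the irreducible relative invariants $f_1,...,f_r$ of $P$ on its nilradical. Their weights form a base of a root system, which defines a linkage order $\up$ on the characters of $P$. Let $m_V(\chi)$ be the multiplicity in $V$ of the character $-\chi$ of the Levi factor. Our main result, Theorem 5.1, gives
$$\dim{\rm Hom}_{\mf g}(M_\mu,M_\lmd\otimes V)=\max\{m_V(\lmd_1-\mu_1)\mid \lmd_1\up\lmd,\;\mu\up\mu_1\}.\eqno(1.1)$$
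More precisely, the symbols of the corresponding operators are the products of one monomial in $f_1,...,f_r$ with the sections of one line bundle on $T^*(G/P)$. Thus we also know which orders occur in each isotypic component. We do not treat singular vectors that generate Levi modules of dimension greater than one.

The proof uses complex powers, as in [MFF] and [X], but only near a rational curve in the divisor $f_i=0$ of $T^*(G/P)$. There the problem becomes one on $\mbb{P}^1$, and we perform a reflection by cutting and regluing. Working with one projective line at a time is the idea of Demazure's proof of Bott's theorem [D]. Our reflection group is modeled on Namikawa's Weyl group [N2]. The control of quantizations by symplectic leaves of codimension two is an idea taken from Losev [Lo], and quantized line bundles are studied in [BPW].

In Section 2, we translate the problem into one about symbols and define the reflections. In Section 3, we show that they preserve the local solutions. In Section 4, we construct the invariant operators and the root system. In Section 5, we prove completeness and give the application.

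\section{Differential Operators and Relative Invariants}

In this section, we first relate singular vectors to differential operators and obtain a lower bound for their number. Then we attach reflections to the relative invariants of $P$.

Let $G$ be a simply connected complex semisimple group with Lie algebra $\mf g$. Let $P$ be a parabolic subgroup with Levi factor $L$ and Lie algebra $\mf p=\mf l\oplus\mf n$. Denote by $\mf z$ the center of $\mf l$. We identify $\mf z^*$ with the space of characters of $\mf p$, and write $\Lambda\subset\mf z^*$ for the lattice of characters of $P$. Let $2\rho$ be the character of $P$ on $\bigwedge^{\rm top}\mf n$. For $\lmd\in\mf z^*$, set
$$M_\lmd=U(\mf g)\otimes_{U(\mf p)}\mbb{C}_{\lmd-\rho}.\eqno(2.1)$$
Throughout, $V$ is a finite-dimensional $G$-module. We put
$$S_V(\lmd,\mu)={\rm Hom}_{\mf g}(M_\mu,M_\lmd\otimes V),\qquad m_V(\chi)=\dim\,(V\otimes\mbb{C}_\chi)^{\mf l}.\eqno(2.2)$$
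Thus $S_V(\lmd,\mu)$ is the space of vectors in $M_\lmd\otimes V$ on which $\mf p$ acts by $\mu-\rho$. It vanishes unless $\lmd-\mu\in\Lambda$. {\it All pairs $(\lmd,\mu)$ below satisfy $\lmd-\mu\in\Lambda$.}

For $\chi\in\Lambda$, let $\cL_\chi$ denote the line bundle $G\times_P\mbb{C}_\chi$ and also its pullback to
$$X=T^*(G/P)=G\times_P\mf n.\eqno(2.3)$$
The canonical bundle of $G/P$ is $\cL_{2\rho}$. Write $F_\lmd=\cL_{\rho-\lmd}$. For general $\lmd$ this line bundle exists only locally. Nevertheless, the sheaf of differential operators from $F_\lmd$ to $F_\mu$ is globally defined (cf. [BB]). It is the homogeneous sheaf associated with the $P$-module $M_\lmd\otimes\mbb{C}_{\rho-\mu}$. Let $\cD(\lmd,\mu)$ be its space of global sections, filtered by order. Frobenius reciprocity and the principal symbol give
$$(\cD(\lmd,\mu)\otimes V)^G\cong S_V(\lmd,\mu),\qquad \gr\cD(\lmd,\mu)\subset\G(X,\cL_{\lmd-\mu}).\eqno(2.4)$$
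Symbols multiply under composition. Hence a composite of nonzero operators is nonzero. \psp

{\bf Lemma 2.1}. {\it We have} $\dim S_V(\lmd,\mu)\geq m_V(\lmd-\mu)$.

{\it Proof}. Fix $\chi=\lmd-\mu$. Then $S_V(\lmd,\lmd-\chi)$ is the kernel of a map between fixed finite-dimensional spaces that depends polynomially on $\lmd$. Its dimension is therefore minimal on a nonempty Zariski open set. For a Zariski dense set of $\lmd$, the module $M_\lmd$ is simple [Ja], hence isomorphic to its contragredient dual. As a $\mf p$-module, this dual is coinduced from the $\mf l$-module $\mbb{C}_{\lmd-\rho}$. For such $\lmd$ the dimension is $m_V(\chi)$ by Frobenius reciprocity.$\qquad\Box$ \psp

We recall some geometry of the symplectic variety $X$. The group $P$ has a dense orbit in $\mf n$, and the moment map $X\to\mf g$ is proper and generically finite [R]. Let
$$\pi:X\to X_0={\rm Spec}\,\G(X,\cO)\eqno(2.5)$$
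be the first map in its Stein factorization. It is a crepant resolution. So $X_0$ has rational singularities and is Cohen-Macaulay. The group $G$ has finitely many orbits in $X_0$, all of even dimension. The preimage in $X$ of an orbit of codimension $2c$ has codimension at least $c$ [BM]. Let $X^\flat$ be the preimage of the orbits of codimension at most two. Its complement has codimension at least two.

Let $f_1,...,f_r\in\mbb{C}[\mf n]=S(\mf g/\mf p)$ be the irreducible $P$-semi-invariants, taken up to scalars. Denote the weight of $f_i$ by $-\al_i$. The $\al_i$ are linearly independent, because a $P$-invariant rational function on $\mf n$ is constant. We view $f_i$ as a $G$-invariant section of $\cL_{\al_i}$ on $X$, and denote its divisor by $D_i$. The $D_i$ are all the $G$-stable prime divisors of $X$, and also all the exceptional divisors of $\pi$. Each $\pi(D_i)$ is the closure of an orbit of codimension two.

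At a point of such an orbit, $X_0$ is analytically the product of a Kleinian singularity and a ball. By the equivariant Darboux theorem, this decomposition can be taken symplectic (cf. [N1, Section 1]). Thus the point has a neighborhood whose preimage is
$$Y=S\times B.\eqno(2.6)$$
Here $S$ is the minimal resolution of a ball in $\mbb{C}^2$ modulo a finite subgroup of $SL_2$, and $B$ is a ball in a symplectic vector space. We call $Y$ a {\it slice neighborhood}. It satisfies $H^1(Y,\cO)=H^2(Y,\cO)=0$. The exceptional curves $C\subset S$ are $(-2)$-curves that form a Dynkin diagram of type $A$, $D$ or $E$. The divisors $C\times B$ are the components of the sets $D_i\cap Y$. \psp

{\bf Lemma 2.2}. {\it The group $G$ acts transitively on the complete irreducible curves in $D_i\cap X^\flat$. The curves of $S$ that belong to $D_i$ form a disjoint union of diagrams $A_1$, or a disjoint union of diagrams $A_2$.}

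{\it Proof}. These curves are components of the fibers of $\pi$ over one orbit. Since $D_i$ is irreducible, the stabilizer of a point of this orbit permutes transitively those lying over the point. This proves the first statement. Since $G$ is connected, $D_i\cdot C$ is the same for all of them. So they span a forest in which all vertices have the same valence. This valence is $0$ or $1.\qquad\Box$ \psp

For such a curve $C$, we have $D_i\cdot C=-2$ in the first case and $D_i\cdot C=-1$ in the second. Define a linear function $\al_i^\vee$ and a reflection $s_i$ on $\mf z^*$ by
$$\la\chi,\al_i^\vee\ra=\frac{2\deg(\cL_\chi|_C)}{D_i\cdot C}\quad(\chi\in\Lambda),\qquad s_i\lmd=\lmd-\la\lmd,\al_i^\vee\ra\al_i.\eqno(2.7)$$
The function $\al_i^\vee$ is integral on $\Lambda$. Moreover $\la\al_i,\al_i^\vee\ra=2$, and $\la\al_j,\al_i^\vee\ra\leq0$ for $j\neq i$.

Let $a,b\in\mbb{C}$ be such that $a-b$ is a nonnegative integer. We assign to $(a,b)$ a type, a new pair $(a',b')$ and an integer $t$ with $0\leq t\leq a-b$:
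$$\begin{array}{c|l|c|c}
\mbox{type}&\mbox{condition}&(a',b')&t\\ \hline
{\rm I}&a,b\in\mbb{Z},\;\;a>0>b,\;\;a\geq-b&(-a,b)&a\\
{\rm II}&a,b\in\mbb{Z},\;\;a>0>b,\;\;a<-b&(a,-b)&-b\\
{\rm III}&\mbox{all other cases}&(-a,-b)&a-b
\end{array}\eqno(2.8)$$
Suppose that $a=\la\lmd,\al_i^\vee\ra$ and $b=\la\mu,\al_i^\vee\ra$ satisfy $a-b>0$. The {\it move at $i$} replaces $(\lmd,\mu)$ by
$$(\lmd',\mu')=(s_i\lmd,\mu),\quad(\lmd,s_i\mu)\quad\mbox{or}\quad(s_i\lmd,s_i\mu)\eqno(2.9)$$
in type I, II or III, respectively. In each case,
$$\lmd'-\mu'=\lmd-\mu-t\al_i,\qquad t>0.\eqno(2.10)$$
A pair is {\it terminal} if it admits no move, that is, if $\la\lmd-\mu,\al_i^\vee\ra\leq0$ for all $i$.

\section{Complex Powers and Local Symbols}

In this section, we prove that on every slice neighborhood a move divides the set of symbols by $f_i^t$.

We begin with $\mbb{P}^1$. Let $z$ and $w=-1/z$ be its coordinates, and write $\ptl=\ptl_z$. Let $F_a=\cO(a-1)$ be the densities of weight $(1-a)/2$. The algebra $sl_2$ acts on $F_a$ by
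$$\ptl,\qquad z\ptl+(1-a)/2,\qquad z^2\ptl+(1-a)z.\eqno(3.1)$$
For a formal pseudo-differential operator $u:F_a\to F_b$, put
$$\phi(u)=(z^2\ptl+(1-b)z)u-u(z^2\ptl+(1-a)z).\eqno(3.2)$$
A direct computation gives, for any $m\in\mbb{C}$,
$$\phi(\ptl^m)=(a-b-2m)z\ptl^m-m(m-a)\ptl^{m-1},\qquad\phi(zu)=z^2u+z\phi(u).\eqno(3.3)$$
It follows that $\ptl^a:F_a\to F_{-a}$ commutes with $sl_2$. This operator is also compatible with the change of coordinate:
$$\ptl_w^a\,z^{1-a}=z^{1+a}\,\ptl^a.\eqno(3.4)$$
Indeed, for $a\in\mbb{N}$ this is Bol's identity $(z^2\ptl)^a=z^{a+1}\ptl^az^{a-1}$. After removal of the leading factor, the coefficients on both sides are polynomials in $a$. So (3.4) holds for every $a$, with matching branches.

Let $k=a-b$ be a nonnegative integer. According to the type in (2.8), define
$$u'=u\,\ptl^{-a},\qquad u'=\ptl^b\,u\qquad\mbox{or}\qquad u'=\ptl^b\,u\,\ptl^{-a}.\eqno(3.5)$$
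In the last case we use the same branch in both factors. By (3.4), this is an isomorphism from the sheaf of formal pseudo-differential operators $F_a\to F_b$ to that of operators $F_{a'}\to F_{b'}$. It commutes with $sl_2$ and lowers the order by $t$. \psp

{\bf Lemma 3.1}. {\it Let $u:F_a\to F_b$ be a formal pseudo-differential operator defined on all of $\mbb{P}^1$. Then both $u$ and $u'$ are differential operators.}

{\it Proof}. Suppose that $u$ is nonzero modulo differential operators. Its leading term in this quotient has some order $-j<0$. This term is a nonzero section of $\cO(-2j-k)$, which is impossible. So $u$ is a differential operator.

The global differential operators of bounded order form a finite-dimensional $sl_2$-module. A highest weight vector in it commutes with $\ptl$ and is homogeneous. Hence it is a multiple of some $\ptl^m$, and its weight is $j=2m-k\geq0$. We claim that $m\geq t$.

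This is clear if $m\geq k$. Suppose that $m<k$, so that $m-j=k-m\geq1$. By (3.3),
$$0=\phi^{j+1}(\ptl^m)\equiv\pm\prod_{p=k-m}^mp(p-a)\cdot\ptl^{m-j-1}\eqno(3.6)$$
modulo left multiples of $z$. So $a$ is an integer with $k-m\leq a\leq m$, and the same is true of $-b=k-a$. Thus the type is I or II, and $m\geq\max(a,-b)=t$.

Consequently $(\ptl^m)'=\ptl^{m-t}$ is a differential operator in the chart $z$. The highest weight vectors generate the module, and (3.5) commutes with $sl_2$. So every $u'$ is a differential operator in the chart $z$. The same argument applies in the chart $w.\qquad\Box$ \psp

To transport this lemma to $X$, we use formal quantizations. A {\it quantization} of a complex symplectic manifold $Y$ is a sheaf $\cA$ of $\mbb{C}[[\hbar]]$-algebras with $\cA/\hbar\cA=\cO_Y$ that is locally isomorphic to the Moyal algebra. Isomorphisms are required to be the identity modulo $\hbar$.

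Let $Z$ be a complex manifold and let $\cL$ be a formal complex linear combination of line bundles on $Z$. The differential operators on $K_Z^{1/2}\otimes\cL^{-1}$ give a quantization of $T^*Z$. Its local sections are total symbols $\sum_{j\geq0}\hbar^ju_j(z,\xi)$, where $\xi=\hbar\ptl_z$, with the usual rules of composition and change of coordinates.

We use the following facts about {\it periods}. See [NT] for the holomorphic theory, and [BK] and [BPW] for its algebraic form. We normalize the period by (Q2).

\begin{description}
\item[(Q1)] Every quantization has a period in $H^2(Y,\mbb{C})[[\hbar]]$. It is invariant under isomorphisms and compatible with restriction to open subsets. If $H^1(Y,\cO)=H^2(Y,\cO)=0$, then two quantizations with the same period are isomorphic.
\item[(Q2)] The period of the above quantization of $T^*Z$ is the pullback of $c_1(\cL)$.
\end{description}

A {\it quantized line bundle} is a pair $(\cA,\cT)$, where $\cT$ is a locally free right $\cA$-module of rank one. Its {\it reduction} is the line bundle $\cL=\cT/\hbar\cT$. Set
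$$\Sigma(\cA,\cT)={\rm image}\,(\G(Y,\cT)\to\G(Y,\cL)).\eqno(3.7)$$
If $H^1(Y,\cO)=0$, two $\cA$-modules with the same reduction are isomorphic by a map that is the identity on $\cL$. Indeed, the successive obstructions lie in $H^1(Y,\cO)$. So under the hypothesis of (Q1), the pair $(\cA,\cT)$ and the space (3.7) are determined by the period and $\cL$.

Now let $Y=S\times B$ be a slice neighborhood. For an exceptional curve $C$, write $[C]$ for the class of $C\times B$. Define $s_C\gamma=\gamma+(\gamma\cdot C)[C]$ for $\gamma\in H^2(Y,\mbb{C})$. \psp

{\bf Lemma 3.2}. {\it Let $(\cA,\cT)$ be a quantized line bundle on $Y$ with period $\lmd\in H^2(Y,\mbb{C})$ and reduction $\cL$. Put $\mu=\lmd-c_1(\cL)$, $a=-\lmd\cdot C$ and $b=-\mu\cdot C$, and assume that $a-b\geq0$. Let $t$ be given by (2.8), and let $(\lmd',\mu')$ be given by (2.9) with $s_C$ in place of $s_i$. Then there is a quantized line bundle $(\cA',\cT')$ with period $\lmd'$ and reduction $\cL'=\cL(-t(C\times B))$ such that}
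$$\mu'=\lmd'-c_1(\cL'),\qquad\Sigma(\cA',\cT')=\Sigma(\cA,\cT)\;\;\mbox{\it inside}\;\;\G(Y,\cL).\eqno(3.8)$$

{\it Proof}. Contract $C$ to a singularity $\mbb{C}^2/\pm1$ and apply the equivariant Darboux theorem. This identifies a neighborhood of $C$ in $S$ symplectically with a round tube about the zero section of $T^*\mbb{P}^1$. Let $N$ be the product of this tube with $B$, and put $D=C\times B$. Then $H^1(N,\cO)=H^2(N,\cO)=0$.

We regard $N$ as an open subset of $T^*(\mbb{P}^1\times\mbb{C}^d)$, where $2d=\dim B$. Let $(\cA_a,\cT_{a,b})$ be the quantized line bundle on $N$ given by the operators on $F_a$ and the operators $F_a\to F_b$. By (Q2), its period has degree $-a$ on $C$. Its reduction has degree $b-a$. Hence (Q1) lets us identify
$$(\cA,\cT)|_N=(\cA_a,\cT_{a,b}).\eqno(3.9)$$

On $N\setminus D$ we have $\xi\neq0$, so (3.5) makes sense with $\xi=\hbar\ptl$ in place of $\ptl$. It gives an isomorphism
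$$(\cA_a,\cT_{a,b})|_{N\setminus D}\cong(\cA_{a'},\cT_{a',b'})|_{N\setminus D}.\eqno(3.10)$$
On the algebras, this is the identity in type II and conjugation by $\xi^a$ in the other types. On the reductions, it is multiplication by $\xi^{-t}$. Define $(\cA',\cT')$ by gluing $(\cA,\cT)|_{Y\setminus D}$ to $(\cA_{a'},\cT_{a',b'})$ on $N$ by (3.10). Its reduction is $\cL(-tD)$.

The periods of $\cA$ and $\cA'$ agree on $Y\setminus D$. By the Gysin sequence, they differ by a multiple of $[C]$. The period of $\cA'$ has degree $-a'$ on $C$, so it equals $\lmd'$. The first formula in (3.8) now follows from (2.8).

For the second formula, it suffices to show that (3.10) identifies $\G(N,\cT_{a,b})$ with $\G(N,\cT_{a',b'})$. Take $u\in\G(N\setminus D,\cT_{a,b})$. Evaluate its total symbol at a point of $B$ and expand it in a Laurent series in $\xi$. Give $\xi$ and $\hbar$ degree one. The changes of coordinates and the map (3.10) are homogeneous and do not involve $B$. So the component of $u$ of degree $m$ is $\hbar^m$ times a global formal pseudo-differential operator $F_a\to F_b$ on $\mbb{P}^1$.

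By Lemma 3.1, neither $u$ nor $u'$ contains negative powers of $\xi$. Thus both extend across $D$. Since (3.10) is bijective on $N\setminus D$, the assertion follows.$\qquad\Box$ \psp

The operators on $F_\lmd$ and the operators $F_\lmd\to F_\mu$ give a quantized line bundle $(\cA_\lmd,\cT_{\lmd,\mu})$ on $X$. Its period is $c_1(\cL_\lmd)$ and its reduction is $\cL_{\lmd-\mu}$. Let $\Sigma_Y(\lmd,\mu)$ be the space (3.7) for its restriction to $Y$. If $u\in\cD(\lmd,\mu)$ has order $m$, then $\hbar^mu$ is a section of $\cT_{\lmd,\mu}$. So the symbol of $u$ lies in $\Sigma_Y(\lmd,\mu)$. \psp

{\bf Proposition 3.3}. {\it Let $(\lmd',\mu')$ be obtained from $(\lmd,\mu)$ by the move at $i$. Then for every slice neighborhood $Y$,}
$$\Sigma_Y(\lmd,\mu)=f_i^t\,\Sigma_Y(\lmd',\mu').\eqno(3.11)$$

{\it Proof}. The spaces in (3.11) depend only on periods and reductions. So it suffices to realize the move on $Y$ by successive applications of Lemma 3.2. If $D_i$ does not meet $Y$, then $f_i$ is invertible on $Y$ and the period does not change. If the curves of $D_i$ in $S$ are disjoint, we apply the lemma once to each of them.

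In the remaining case, we treat the diagrams $A_2$ one after another. Let $C_1,C_2$ be the curves of one of them. By (2.7), the numbers $(a,b)$ of Lemma 3.2 are $(x,y)=(a/2,b/2)$ on both curves, where now $a=\la\lmd,\al_i^\vee\ra$ and $b=\la\mu,\al_i^\vee\ra$. We apply the lemma at $C_1$, then $C_2$, then $C_1$. The following table lists the pair that is met at each step and its type.
$$\begin{array}{l|c|c|c}
\mbox{move at }i&C_1&C_2&C_1\\ \hline
{\rm III}&(x,y),\;{\rm III}&(2x,2y),\;{\rm III}&(x,y),\;{\rm III}\\
{\rm I},\;x\in\mbb{Z}&(x,y),\;{\rm I}&(2x,y),\;{\rm I}&(x,y),\;{\rm I}\\
{\rm II},\;x\in\mbb{Z}&(x,y),\;{\rm II}&(x,2y),\;{\rm II}&(x,y),\;{\rm II}\\
{\rm I},\;x\notin\mbb{Z}&(x,y),\;{\rm III}&(2x,2y),\;{\rm I}&(x,-y),\;{\rm III}\\
{\rm II},\;x\notin\mbb{Z}&(x,y),\;{\rm III}&(2x,2y),\;{\rm II}&(-x,y),\;{\rm III}
\end{array}$$
In each row, a class that (2.9) reflects is transformed by $s_{C_1}s_{C_2}s_{C_1}$. This subtracts $a([C_1]+[C_2])$ from $\lmd$, or $b([C_1]+[C_2])$ from $\mu$. A class that (2.9) does not reflect is unchanged.

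After all diagrams have been treated, we reach the classes of $(\lmd',\mu')$. The $[C]$ are linearly independent, so (2.10) shows that the reduction has become $\cL_{\lmd-\mu}(-tD_i)$. Multiplication by $f_i^t$ identifies $\cL_{\lmd'-\mu'}$ with this bundle.$\qquad\Box$

\section{Invariant Operators and the Root System}

In this section, we pass from local symbols to global invariant operators. Then we show that the $\al_i$ form a base of a root system and study its linkage order. \psp

{\bf Lemma 4.1}. {\it Suppose that a finite sequence of moves takes $(\lmd,\mu)$ to a pair $(\kappa,\kappa)$. Write $\lmd-\mu=\sum e_i\al_i$. Then $\cD(\lmd,\mu)$ contains a $G$-invariant operator with symbol $f=\prod f_i^{e_i}$.}

{\it Proof}. Put $\cL=\cL_{\lmd-\mu}=\cO(\sum e_iD_i)$ and $\cT=\cT_{\lmd,\mu}$. The divisor is effective and exceptional, and $X_0$ is normal. Hence $\pi_*\cL=f\cO_{X_0}$, both algebraically and analytically. Since $1\in\Sigma_Y(\kappa,\kappa)$, Proposition 3.3 gives a section $\theta_Y\in\G(Y,\cT)$ with reduction $f$ on every slice neighborhood $Y$.

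Let $m$ be the degree of $f$. Suppose that we have a global section $\theta$, with symbol $f$, of the sheaf of operators of order at most $m$ modulo those of order at most $m-k$. This holds for $k=1$. The obstruction to passing from $k$ to $k+1$ is a class
$$o\in H^1(G/P,S^{m-k}T\otimes\cL)\subset H^1(X,\cL)=\G(X_0,R^1\pi_*\cL),\eqno(4.1)$$
where $T$ is the tangent bundle of $G/P$. The image of $o$ in $H^1(Y,\cL)$ is the obstruction to lifting $\hbar^m\theta$ from $\cT/\hbar^k\cT$ to $\cT/\hbar^{k+1}\cT$ on $Y$.

Every section of $\cL$ on $Y$ is $f$ times a function. Every function on $Y$ lifts to $\cA_\lmd$, because $H^1(Y,\cO)=0$. Working order by order in $\hbar$, we find $v\in\G(Y,\cA_\lmd)$ with $\hbar^m\theta\equiv\theta_Yv$ modulo $\hbar^k$. Therefore $o$ vanishes on $Y$.

Let $Z\subset X_0$ be the support of $o$. It lies in the locus where the fibers of $\pi$ have positive dimension. The comparison theorem for proper morphisms shows that $Z$ contains no $\pi(D_i)$. Hence $Z$ has codimension at least three, and $\pi^{-1}(Z)$ has codimension at least two. By the Leray sequence, the restriction of $o$ to $X\setminus\pi^{-1}(Z)$ comes from
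$$H^1(X_0\setminus Z,\pi_*\cL)\cong H^2_Z(X_0,\cO).\eqno(4.2)$$
This group is zero, since $X_0$ is Cohen-Macaulay. The restriction map on $H^1(X,\cL)$ is injective, since $X$ is smooth and we removed a set of codimension at least two. So $o=0$.

By induction on $k$, we obtain an operator with symbol $f$. Its $G$-invariant component has the same symbol.$\qquad\Box$ \psp

Let $W$ be the group generated by $s_1,...,s_r$, and put $\Phi=W\{\al_1,...,\al_r\}$. We equip $\Lambda\otimes\mbb{R}$ with the inner product given by the Killing form. \psp

{\bf Proposition 4.2}. {\it Each $s_i$ is induced by an element of $N_G(L)$. The group $W$ is finite, $\Phi$ is a reduced root system with base $\{\al_1,...,\al_r\}$, and}
$$m_V(w\chi)=m_V(\chi)\qquad\mbox{\it for}\;\;w\in W,\;\chi\in\Lambda.\eqno(4.3)$$

{\it Proof}. Suppose that $\la\lmd,\al_i^\vee\ra$ is a positive integer. The move at $i$ takes $(\lmd,s_i\lmd)$ to $(s_i\lmd,s_i\lmd)$. By Lemma 4.1 and (2.4), there is a nonzero map $M_{s_i\lmd}\to M_\lmd$. So these two modules have the same infinitesimal character. This means that $s_i\lmd+\rho_{\mf l}$ and $\lmd+\rho_{\mf l}$ are conjugate under the Weyl group of $G$, where $\rho_{\mf l}$ is the half sum of the positive roots of $\mf l$.

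These $\lmd$ are Zariski dense in $\mf z^*$. Hence a single element of that Weyl group works for all $\lmd$. It preserves $\mf z^*$ and acts there as $s_i$, so it is represented in $N_G(L)$. This proves (4.3) and the finiteness of $W$. It also shows that $s_i$ is the orthogonal reflection in $\al_i$. The $\al_i$ are linearly independent, and their Cartan numbers $\la\al_j,\al_i^\vee\ra$ are nonpositive integers for $j\neq i$. So they form a base of the reduced root system $\Phi.\qquad\Box$ \psp

In particular, $\al_i^\vee=2\al_i/(\al_i,\al_i)$. Thus $\Phi$ and the moves are determined by the weights of the $f_i$ alone. Let $\up$ be the partial order on $\mf z^*$ generated by
$$s_\beta\lmd\up\lmd\qquad\mbox{for}\;\;\beta\in\Phi^+\;\;\mbox{with}\;\;\la\lmd,\beta^\vee\ra\in\{1,2,3,...\}.\eqno(4.4)$$
If $\la\lmd,\al_i^\vee\ra\in\mbb{Z}$, we write $\{\lmd,s_i\lmd\}=\{\lmd_-,\lmd_+\}$ with $\lmd_-\up\lmd_+$. The next lemma is the usual lifting property. \psp

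{\bf Lemma 4.3}. {\it Let $\kappa\up\lmd$. If $\la\lmd,\al_i^\vee\ra\notin\mbb{Z}$, then $s_i\kappa\up s_i\lmd$. Otherwise $\kappa_-\up\lmd_-$ and $\kappa_+\up\lmd_+$.}

{\it Proof}. The value of $\al_i^\vee$ is constant modulo $\mbb{Z}$ along a chain of steps (4.4). So we may assume that $\kappa=s_\beta\lmd$ is one step. If $\beta=\al_i$, we are in the integral case and $\kappa_\pm=\lmd_\pm$. If $\beta\neq\al_i$, then $s_i\beta\in\Phi^+$, and therefore $s_i\kappa\up s_i\lmd$. In the integral case, it follows that $\kappa_-$ lies below both $\lmd$ and $s_i\lmd$. Likewise $\lmd_+$ lies above both $\kappa$ and $s_i\kappa.\qquad\Box$ \psp

{\bf Proposition 4.4}. {\it Every sequence of moves starting from $(\lmd,\mu)$ is finite. Let $(\lmd^*,\mu^*)$ be a terminal pair reached by such a sequence.}

(i) {\it There are $\lmd_1\up\lmd$, $\mu\up\mu_1$ and $w\in W$ with $(\lmd^*,\mu^*)=(w\lmd_1,w\mu_1)$.}

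(ii) {\it If $\mu\up\lmd$, then $\lmd^*=\mu^*$, and $\cD(\lmd,\mu)$ contains a nonzero invariant operator.}

{\it Proof}. By (2.10) and $t\leq a-b$, a move takes $\chi=\lmd-\mu$ to a point of the segment from $\chi$ to $s_i\chi$. So the norm of $\chi$ does not increase. A ball contains finitely many points of $\Lambda$, and each move subtracts a positive multiple of some $\al_i$. Hence the sequence is finite.

For (i), let $\Pi(\lmd,\mu)$ be the set of all $(w\lmd_1,w\mu_1)$ with $\lmd_1\up\lmd$, $\mu\up\mu_1$ and $w\in W$. It suffices to prove $\Pi(\lmd',\mu')\subset\Pi(\lmd,\mu)$ for one move. Let $\lmd_1\up\lmd'$ and $\mu'\up\mu_1$. In types I and II, we have $\lmd'\up\lmd$ and $\mu\up\mu'$, and there is nothing to prove. In type III, we apply Lemma 4.3 in three cases.

If $a\notin\mbb{Z}$, then $s_i\lmd_1\up\lmd$ and $\mu\up s_i\mu_1$.

If $a,b\in\mbb{Z}$ and $b\geq0$, then $\lmd=\lmd_+$ and $\mu=\mu_+$. So both $\lmd_1$ and $s_i\lmd_1$ lie below $\lmd$, and one of $\mu_1$, $s_i\mu_1$ lies above $\mu$.

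If $a,b\in\mbb{Z}$ and $a\leq0$, then $\lmd=\lmd_-$ and $\mu=\mu_-$. So one of $\lmd_1$, $s_i\lmd_1$ lies below $\lmd$, and both $\mu_1$ and $s_i\mu_1$ lie above $\mu$.

In every case $(\lmd_1,\mu_1)\in\Pi(\lmd,\mu)$, which proves (i).

For (ii), note that $(\lmd',\mu')$ is $(s_i\lmd,s_i\mu)$ when $a\notin\mbb{Z}$. When $a\in\mbb{Z}$, it is $(\lmd_-,\mu_-)$ or $(\lmd_+,\mu_+)$. By Lemma 4.3, moves preserve the relation $\mu\up\lmd$. Hence $\nu=\lmd^*-\mu^*=\sum c_i\al_i$ with $c_i\geq0$. The pair is terminal, so $(\nu,\nu)=\sum c_i(\nu,\al_i)\leq0$. Thus $\nu=0$, and Lemma 4.1 applies.$\qquad\Box$

\section{Completeness}

In this section, we show that the local conditions of Section 3 are the only conditions on a symbol. \psp

{\bf Theorem 5.1}. {\it Let $\lmd,\mu\in\mf z^*$ with $\lmd-\mu\in\Lambda$. Apply moves to $(\lmd,\mu)$, in any order, until a terminal pair $(\lmd^*,\mu^*)$ is reached. Put $\nu=\lmd^*-\mu^*$ and write $\lmd-\mu-\nu=\sum e_i\al_i$. Then}
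$$\gr\cD(\lmd,\mu)=f_1^{e_1}\cdots f_r^{e_r}\;\G(X,\cL_\nu).\eqno(5.1)$$
{\it Moreover, for every finite-dimensional $G$-module $V$,}
$$\dim S_V(\lmd,\mu)=m_V(\nu)=\max\{m_V(\lmd_1-\mu_1)\mid\lmd_1\up\lmd,\;\mu\up\mu_1\}.\eqno(5.2)$$

{\it Proof}. For each $i$, choose a slice neighborhood $Y$ that meets $D_i$. By Proposition 3.3, the symbol of any operator in $\cD(\lmd,\mu)$ is divisible on $Y$ by $f_i^{e_i}$. Hence it vanishes along $D_i$ to order at least $e_i$. This proves the inclusion $\subset$ in (5.1). We compute the multiplicities of the right-hand side. \psp

{\bf Claim}. {\it If $\nu\in\Lambda$ satisfies $\la\nu,\al_i^\vee\ra\leq0$ for all $i$, then}
$$\dim\,(\G(X,\cL_\nu)\otimes V)^G=m_V(\nu).\eqno(5.3)$$

We prove the Claim by changing the parabolic subgroup until $\cL_\nu$ becomes nef. For a parabolic subgroup $R$ with Levi factor $L$ and nilradical $\mf n_R$, put
$$X_R=G\times_R\mf n_R\;\subset\;\tilde X_R=G\times_R(\mf z\oplus\mf n_R).\eqno(5.4)$$
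The projection $\tilde X_R\to\mf z$ is smooth, and $X_R$ is its fiber over $0$. Let $\mf z^\circ$ be the set of elements of $\mf z$ with centralizer $L$. It is the complement of finitely many hyperplanes. The part of $\tilde X_R$ over $\mf z^\circ$ is $G/L\times\mf z^\circ$.

The character $\nu$ defines a line bundle $\cL_\nu$ on each of these spaces. Let $X_R^\flat$ be the set of points of $X_R$ whose image in $\mf g$ lies in an orbit of dimension at least $\dim X-2$. Its complement has codimension at least two, so
$$\G(X_R,\cL_\nu)=\G(X_R^\flat,\cL_\nu).\eqno(5.5)$$
Call $R$ {\it good} if $\cL_\nu$ has nonnegative degree on every complete curve in $X_R^\flat$. A complete irreducible curve in $X^\flat$ sweeps out one of the $D_i$ under $G$. So $P$ is good by (2.7).

Suppose that $R$ is good and that $\cL_\nu$ is not nef on $G/R$. Then there is a parabolic subgroup $Q$, minimal among those properly containing $R$, such that $\cL_\nu^{-1}$ is ample on $Q/R$. Let $\mf q$ be its Lie algebra. Let $R'\subset Q$ be the other parabolic subgroup with Levi factor $L$. The natural maps from $\tilde X_R$ and $\tilde X_{R'}$ to $(G\times_Q\mf q)\times\mf z$ are proper. On $G/L\times\mf z^\circ$ they agree and are injective. Hence they factor through proper birational maps
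$$\tilde X_R\stackrel{p}{\longrightarrow}{\cal Y}\stackrel{p'}{\longleftarrow}\tilde X_{R'},\eqno(5.6)$$
where ${\cal Y}$ is the normalization of their common image.

The bundle $\cL_\nu^{-1}$ is ample on each fiber of $p$. Since $R$ is good, the fibers through points of $X_R^\flat$ are finite. By Zariski's main theorem, $p$ is an isomorphism over a $G$-stable open set ${\cal Y}^\circ$ containing $p(X_R^\flat)$. In particular, ${\cal Y}^\circ$ is smooth.

The map $p'$ contracts no divisor. Indeed, such a divisor would be the preimage of a hyperplane of $\mf z$, so it would contain $X_{R'}$. But $p'$ has finite fibers at general points of $X_{R'}$. The exceptional locus of a birational morphism to a smooth variety has pure codimension one. Hence $p'$ is also an isomorphism over ${\cal Y}^\circ$.

The sets $X_R^\flat$ and $X_{R'}^\flat$ are the preimages of the same subset of $\mf g\times\mf z$. Therefore (5.6) identifies them. The two bundles $\cL_\nu$ on ${\cal Y}^\circ$ agree equivariantly on $G/L\times\mf z^\circ$. Each divisor in the complement of this set is cut out by a linear form on $\mf z$. After multiplication by powers of these forms, the identification extends to an equivariant isomorphism on ${\cal Y}^\circ$. Thus $R'$ is good, and (5.5) gives an isomorphism of $G$-modules
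$$\G(X_R,\cL_\nu)\cong\G(X_{R'},\cL_\nu).\eqno(5.7)$$

Fewer roots of $\mf n_{R'}$ than of $\mf n_R$ have a positive inner product with $\nu$. So after finitely many steps, we may assume that $\cL_\nu$ is nef on $G/R$. Then $H^j(X_R,\cL_\nu)=0$ for $j>0$, by [Br] or by the relative Kawamata-Viehweg theorem. By base change, $(\G(\tilde X_R,\cL_\nu)\otimes V)^G$ is a free graded $\mbb{C}[\mf z]$-module. Its fiber at $0$ is $(\G(X_R,\cL_\nu)\otimes V)^G$. Its fiber at a point of $\mf z^\circ$ is $(\G(G/L,\cL_\nu)\otimes V)^G$, which has dimension $m_V(\nu)$. This proves the Claim. \psp

The Claim, (2.4) and the inclusion already proved give $\dim S_V(\lmd,\mu)\leq m_V(\nu)$.

Conversely, let $\lmd_1\up\lmd$ and $\mu\up\mu_1$. By Proposition 4.4(ii), there are nonzero invariant operators $\theta_1:F_\lmd\to F_{\lmd_1}$ and $\theta_2:F_{\mu_1}\to F_\mu$. The map $u\mapsto\theta_2u\theta_1$ embeds the $G$-module $\cD(\lmd_1,\mu_1)$ in $\cD(\lmd,\mu)$. By Lemma 2.1,
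$$m_V(\lmd_1-\mu_1)\leq\dim S_V(\lmd,\mu)\leq m_V(\nu).\eqno(5.8)$$
By Proposition 4.4(i) and (4.3), the two ends of (5.8) are equal for some pair $(\lmd_1,\mu_1)$. This proves (5.2). The two sides of (5.1) now have the same finite multiplicities, so they are equal.$\qquad\Box$ \psp

For $V=\mbb{C}$, the number $m_V(\chi)$ is $1$ if $\chi=0$, and is $0$ otherwise. So (5.2) says that there is a nonzero invariant operator $\theta:F_\lmd\to F_\mu$ if and only if $\mu\up\lmd$, and that it is unique up to a scalar. If $P$ is a Borel subgroup, the $f_i$ are the negative simple root vectors and $\Phi$ is the root system of $G$. This case of (5.2) is the theorem of [V] and [BGG].

Fix such an operator $\theta$, and put $A_\lmd=\cD(\lmd,\lmd)$. An element $u\in A_\lmd$ is a {\it global symmetry} of $\theta$ if $\theta u\in A_\mu\theta$. It then acts on the local solutions of $\theta$. The elements of $I=\cD(\mu,\lmd)\theta$ act by zero, and are called {\it trivial}. \psp

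{\bf Corollary 5.2}. {\it Every element of $A_\lmd$ is a global symmetry of $\theta$, and $I$ is a two-sided ideal of $A_\lmd$. Let $\nu$ be the weight that Theorem 5.1 attaches to the pair $(\mu,\lmd)$. Then $-\nu=\sum n_i\al_i$ with $n_i\in\mbb{N}$, and $\gr I$ consists of the functions on $X$ that vanish to order at least $n_i$ along each $D_i$. Moreover,}
$$\dim\,((A_\lmd/I)\otimes V)^G=m_V(0)-\max\{m_V(\mu_1-\lmd_1)\mid\mu_1\up\mu,\;\lmd\up\lmd_1\}.\eqno(5.9)$$

{\it Proof}. Let $f$ be the symbol of $\theta$. By Proposition 4.4(ii) and (5.1), we have $\gr\cD(\lmd,\mu)=f\,\G(X,\cO)$ and $\gr A_\mu=\G(X,\cO)$. Induction on the order gives $\cD(\lmd,\mu)=A_\mu\theta$. This proves the first sentence. The $G$-module $I$ is isomorphic to $\cD(\mu,\lmd)$, and $\gr I=f\,\gr\cD(\mu,\lmd)$. Since $\lmd-\mu$ is a sum of roots $\al_i$, the other statements follow from Theorem 5.1 applied to $(\mu,\lmd).\qquad\Box$ \psp

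For example, let $G/P$ be a quadric of dimension $n\geq3$, and let $\omega$ be the weight with $\cL_{-\omega}=\cO(1)$. The only relative invariant is the quadratic form $f$, and $\al=2\omega$. We have $F_{x\omega}=\cO(x-n/2)$ and $\la x\omega,\al^\vee\ra=x$. Let $x-y$ be a positive integer. By (5.1), the symbols of the operators $F_{x\omega}\to F_{y\omega}$ are
$$\begin{array}{ll}f^{\max(x,-y)}\,\G(X,\cO(|x+y|))&\mbox{if}\;\;x,y\in\mbb{Z}\;\;\mbox{and}\;\;x>0>y,\\[4pt]
f^{x-y}\,\G(X,\cO(x-y))&\mbox{otherwise}.\end{array}\eqno(5.10)$$
For $x=-y\in\{1,2,...\}$, the invariant operator is the $x$-th power of the conformal Laplacian. By Corollary 5.2, its trivial symmetries have as symbols the functions divisible by $f^x$, in agreement with [E] and [GS].

\vspace{0.6cm}

\noindent{\Large \bf References}

\begin{description}

\item[{[BB]}] A. Beilinson and J. Bernstein, A proof of Jantzen conjectures, {\it Adv. Soviet Math.} {\bf 16} (1993), Part 1, 1-50.

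\item[{[BBr]}] W. Borho and J.-L. Brylinski, Differential operators on homogeneous spaces I, {\it Invent. Math.} {\bf 69} (1982), 437-476.

\item[{[BG]}] J. Bernstein and S. I. Gel'fand, Tensor products of finite and infinite dimensional representations of semisimple Lie algebras, {\it Compositio Math.} {\bf 41} (1980), 245-285.

\item[{[BGG]}] I. N. Bernstein, I. M. Gel'fand and S. I. Gel'fand, Structure of representations generated by vectors of highest weight, {\it Funct. Anal. Appl.} {\bf 5} (1971), 1-8.

\item[{[BK]}] R. Bezrukavnikov and D. Kaledin, Fedosov quantization in algebraic context, {\it Mosc. Math. J.} {\bf 4} (2004), 559-592.

\item[{[BM]}] W. Borho and R. MacPherson, Partial resolutions of nilpotent varieties, {\it Ast\'erisque} {\bf 101-102} (1983), 23-74.

\item[{[Bo]}] B. D. Boe, Homomorphisms between generalized Verma modules, {\it Trans. Amer. Math. Soc.} {\bf 288} (1985), 791-799.

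\item[{[BPW]}] T. Braden, N. Proudfoot and B. Webster, Quantizations of conical symplectic resolutions I: local and global structure, {\it Ast\'erisque} {\bf 384} (2016), 1-73.

\item[{[Br]}] B. Broer, Line bundles on the cotangent bundle of the flag variety, {\it Invent. Math.} {\bf 113} (1993), 1-20.

\item[{[D]}] M. Demazure, A very simple proof of Bott's theorem, {\it Invent. Math.} {\bf 33} (1976), 271-272.

\item[{[E]}] M. Eastwood, Higher symmetries of the Laplacian, {\it Ann. of Math. (2)} {\bf 161} (2005), 1645-1665.

\item[{[GS]}] A. R. Gover and J. \v{S}ilhan, Higher symmetries of the conformal powers of the Laplacian on conformally flat manifolds, {\it J. Math. Phys.} {\bf 53} (2012), 032301.

\item[{[Ja]}] J. C. Jantzen, Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren, {\it Math. Ann.} {\bf 226} (1977), 53-65.

\item[{[Jo]}] A. Joseph, The Enright functor on the Bernstein-Gelfand-Gelfand category ${\cal O}$, {\it Invent. Math.} {\bf 67} (1982), 423-445.

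\item[{[L]}] J. Lepowsky, Generalized Verma modules, the Cartan-Helgason theorem, and the Harish-Chandra homomorphism, {\it J. Algebra} {\bf 49} (1977), 470-495.

\item[{[Lo]}] I. Losev, Deformations of symplectic singularities and orbit method for semisimple Lie algebras, {\it Selecta Math. (N.S.)} {\bf 28} (2022), Paper No. 30.

\item[{[M1]}] H. Matumoto, The homomorphisms between scalar generalized Verma modules associated to maximal parabolic subalgebras, {\it Duke Math. J.} {\bf 131} (2006), 75-118.

\item[{[M2]}] H. Matumoto, On the homomorphisms between scalar generalized Verma modules, {\it Compos. Math.} {\bf 150} (2014), 877-892.

\item[{[M3]}] H. Matumoto, Homomorphisms between scalar generalized Verma modules of $gl(n,\mbb{C})$, {\it Int. Math. Res. Not.} (2016), 3525-3547.

\item[{[MFF]}] F. G. Malikov, B. L. Feigin and D. B. Fuchs, Singular vectors in Verma modules over Kac-Moody algebras, {\it Funktsional. Anal. i Prilozhen.} {\bf 20} (1986), no. 2, 25-37.

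\item[{[N1]}] Y. Namikawa, Poisson deformations of affine symplectic varieties, {\it Duke Math. J.} {\bf 156} (2011), 51-85.

\item[{[N2]}] Y. Namikawa, Poisson deformations of affine symplectic varieties, II, {\it Kyoto J. Math.} {\bf 50} (2010), 727-752.

\item[{[NT]}] R. Nest and B. Tsygan, Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems, {\it Asian J. Math.} {\bf 5} (2001), 599-635.

\item[{[R]}] R. W. Richardson, Conjugacy classes in parabolic subgroups of semisimple algebraic groups, {\it Bull. London Math. Soc.} {\bf 6} (1974), 21-24.

\item[{[V]}] D.-N. Verma, Structure of certain induced representations of complex semisimple Lie algebras, {\it Bull. Amer. Math. Soc.} {\bf 74} (1968), 160-166.

\item[{[X]}] X. Xu, Differential-operator representations of $S_n$ and singular vectors in Verma modules, arXiv preprint, March 2009.

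\item[{[Xi]}] W. Xiao, Differential-operator representations of Weyl group and singular vectors in Verma modules, {\it Sci. China Math.} {\bf 61} (2018), 1013-1038.

\end{description}

\end{document}
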